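\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\T}{\mathbb T}
\newcommand{\cL}{\mathcal L}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fe}{\mathfrak e}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fw}{\mathfrak w}
\newcommand{\bM}{\mathbf M}
\newcommand{\bU}{\mathbf U}
\newcommand{\bH}{\mathbf H}
\newcommand{\dd}{\mathrm d}
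\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\rank}{rank}

\title[The M\"obius function and roots of congruences]{Orthogonality of the M\"obius function to rational phases with applications to roots of congruences modulo primes over $\F_q[x]$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $q$ be any odd prime power. We prove that the roots of an irreducible separable polynomial over $\F_q[x]$, of any degree at least two, are equidistributed modulo primes. Over the integers the quadratic case is the theorem of Duke, Friedlander, Iwaniec and T\'oth, and the general case is a conjecture. The main step is to show that the M\"obius function of a curve does not correlate with phases $e(A\overline B/M)$, where $A$, $B$ and the modulus $M$ all depend polynomially on the argument.
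\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Fix a power $q$ of an odd prime $p$. Let $\mu$ be the M\"obius function of $\F_q[x]$, and let $\mathcal M_n$ be the set of monic polynomials of degree $n$. For $\alpha=\sum a_ix^i\in\F_q((1/x))$ put
\[e(\alpha)=\exp\big(2\pi i\Tr_{\F_q/\F_p}(a_{-1})/p\big).\]
A \emph{rational phase of type $(d,m)$} is a function
\[\Phi(h)=1_{\gcd(B(h),M(h))=1}\;e\Big(\frac{A(h)\overline{B(h)}}{M(h)}\Big).\]
Here the bar is the inverse modulo $M(h)$, and $A(h),B(h),M(h)\in\F_q[x]$ have degree at most $m$, with coefficients that are polynomials of degree at most $d$ in the coefficients of $h$ (Definition \ref{phase}). Our first result is the following.

\begin{theorem}[M\"obius is orthogonal to rational phases]\label{main}
There is $c=c(q)>0$ such that every rational phase $\Phi$ of type $(n^{1/200},\exp(n^{1/200}))$ on $\mathcal M_n$ satisfies
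\[\E_{h\in\mathcal M_n}\,\mu(h)\Phi(h)\ll_q\exp(-c\log^2n).\]
\end{theorem}

We prove this on an arbitrary curve (Theorem \ref{curve}), and use it to obtain the principal result of the paper. Let $\T=\F_q((1/x))/\F_q[x]$, with its Haar probability measure. A \emph{box} in $\T^s$ is a set defined by prescribing, in each coordinate, the coefficients of $x^{-1},\dots,x^{-j}$ for some $j\ge0$. The letter $P$ denotes a prime, that is, a monic irreducible polynomial.

\begin{theorem}[Roots of congruences to prime moduli]\label{roots}
Let $F\in\F_q[x][Y]$ be irreducible and separable over $\F_q(x)$, of degree $k\ge2$ in $Y$. Put
\[\mathcal R_n=\{(P,\nu):\ \deg P=n,\ \nu\in\F_q[x]/P,\ F(\nu)\equiv0\bmod P\}.\]
There is $c=c(q,F)>0$ such that, uniformly in boxes $I\subset\T^{k-1}$,
\[\#\Big\{(P,\nu)\in\mathcal R_n:\Big(\frac\nu P,\frac{\nu^2}P,\dots,\frac{\nu^{k-1}}P\Big)\in I\Big\}
=\operatorname{vol}(I)\,|\mathcal R_n|+O_{q,F}\big(q^n\exp(-c\log^2n)\big).\]
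The same holds if $\mathcal R_n$ is restricted to the primes modulo which $F$ has a prescribed factorization type.
\end{theorem}

Let $\F_{q^f}$ be the constant field of $\F_q(x)[Y]/(F)$. For large $n$ the set $\mathcal R_n$ is empty unless $f\mid n$, and then $|\mathcal R_n|\sim fq^n/n$. So the fractions $\nu/P$ are equidistributed, with a discrepancy that decays faster than every power of $n$. No relation between $q$ and $k$ is assumed: the theorem covers all degrees over $\F_3[x]$, for example. We also obtain the joint distribution of different roots.

\begin{corollary}\label{joint}
Suppose that $F$ has Galois group $S_k$. Let $P$ run over the primes of degree $n$ modulo which $F$ splits completely, and let $(\nu_1,\dots,\nu_k)$ run over the orderings of its roots. Then $(\nu_1/P,\dots,\nu_{k-1}/P)$ becomes equidistributed in $\T^{k-1}$ as $n\to\infty$ through the degrees of such primes.
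\end{corollary}

Over the integers, Hooley \cite{Ho} proved equidistribution of the roots when the modulus runs over all integers. For prime moduli the quadratic case is due to Duke, Friedlander and Iwaniec \cite{DFI} and T\'oth \cite{To}. Higher degrees are a well known open problem; see Kowalski and Soundararajan \cite{KS}. Theorem \ref{roots} is the function field analogue of the form of the conjecture proposed by Hrushovski \cite{Hr}, and Corollary \ref{joint} corresponds to conjectures of Kitaoka \cite{Ki}. We know of no published result on this problem in degree at least three over a fixed finite field.

Our starting point is the theorem of Meilin \cite{Me}, who showed that $\mu$ is orthogonal to polynomial phases of fixed degree less than $p/2$, extending work of Bienvenu and L\^e \cite{BL}. Polynomial phases are the case $B=1$, $M=x$ of Theorem \ref{main}. In the range covered by \cite{Me}, the bound there is stronger than ours. Sawin and Shusterman \cite{SS1,SS2} obtained power savings for $\mu$ against Kloosterman fractions, including those attached to quadratic congruences. The short sums in their work require $q$ to be a large power of $p$.

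Our method does not give a power saving, and it does not apply in characteristic two or to inseparable $F$.

\section{Overview of the paper}

Sections \ref{not} and \ref{aux} contain the notation and the tools.

Section \ref{mob} proves Theorem \ref{main}. By Pellet's formula, $\mu$ is a product of local quadratic characters on each ``line'' $\{h+us^p\}$, where $s$ varies. This observation is due to Conrad, Conrad and Gross \cite{CCG} and is the basis of \cite{SS1,SS2}. The conductor is the Wronskian of $h$ and $u$, whose degree is about $p$ times the dimension of the line. When $q$ is small we cannot bound such a short sum on every line, so we use only the lines whose conductor is smooth. On these, differencing as in Graham and Ringrose \cite{GR} removes all the local characters except a chosen set of small ones. A Fourier argument then shows that these lines, although they may be a minority, determine the average over the whole space.

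After differencing we must show that the parity function on a cube $\{\pm1\}^N$ does not correlate with a rational phase. For polynomial phases this is a theorem of Smolensky \cite{Sm}, recently given an exponential bound by Chattopadhyay, Hatami, Lee, Lovett, Tal and Viola \cite{CH}. Like them, we split the variables into blocks and estimate ranks of multiplication operators. The new point is that a modular inverse, which need not have low degree, moves degrees only slightly once an operator of small rank is discarded.

Section \ref{cong} proves Theorem \ref{roots}. The pairs $(P,\nu)$ are places of the curve $F=0$, and $e(\nu/P)$ extends to a rational phase on its divisors. Hooley's method gains a small power of $n$ from the medium-sized prime factors of a modulus, and so gives nothing for primes. However, orthogonality to $\mu$ lets us iterate an identity of Vaughan type, which replaces a prime by a sum of about $\log n$ free divisors. Hooley's gain is then obtained once for each of them.

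\section{Notations}\label{not}

Let $K=\F_q(x)$ and let $L/K$ be a finite separable extension, with constant field $\F_Q$, $Q=q^f$, and genus $g$. Implied constants, and the positive constants $c$ and $C$, may depend on $L/K$ and may change from line to line. We take $n$ large.

Degrees of divisors of $L$ are taken over $\F_Q$. A place $v$ has residue field $k_v$, of size $|v|=Q^{\deg v}$, and $\left(\frac\cdot v\right)$ is the quadratic character of $k_v$. We write $D(v)$ for the coefficient of $v$ in a divisor $D$, and
\[\cL(D)=\{\xi\in L:\dv\xi+D\ge0\},\qquad\Omega(D)=\{\omega:\dv\omega+D\ge0\},\]
where $\omega$ is a differential and both spaces contain $0$. An effective divisor is \emph{reduced} if its coefficients are at most $1$. We set $\mu(\fa)=(-1)^r$ if $\fa$ is a sum of $r$ distinct places, and $\mu(\fa)=0$ otherwise. For $\xi\in\cL(D)$ put $\mu_D(\xi)=\mu(\dv\xi+D)$, with $\mu_D(0)=0$.

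\begin{definition}[Rational phase]\label{phase}
Let $V$ be a finite affine space over $\F_p$. A \emph{family of type $(d,m)$} is a map from $V$ to the polynomials in $\F_q[x]$ of degree at most $m$, all of whose $\F_p$-coordinates are polynomials of degree at most $d$ on $V$. Let $A,B,M$ be such families, with $M$ monic of constant positive degree. Then $1_{\gcd(B,M)=1}\,e(A\overline B/M)$ is a \emph{rational phase of type $(d,m)$}.
\end{definition}

This class is closed under complex conjugation and affine substitutions.

\begin{definition}[Banded operator]\label{band}
Let $N=Jb$ with $b$ odd, and split $\{1,\dots,N\}$ into blocks $I_1,\dots,I_J$ of size $b$. Let $\cF$ be the space of functions $\{\pm1\}^N\to\F_p$, with basis $y_S=\prod_{i\in S}y_i$. Give $y_S$ the weight $w(S)=(|S\cap I_j|-b/2)_{j\le J}$, and give each summand of $\cF^r$ the same basis and weights.

An operator $\cF^r\to\cF^s$ is \emph{$d$-banded} if its matrix entries vanish whenever the two weights differ by more than $d$ in some coordinate. It is \emph{$(d,\varepsilon)$-banded} if it differs from a $d$-banded operator by an operator of rank at most $\varepsilon2^N$.
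\end{definition}

Multiplication by a polynomial of degree $d$ is $d$-banded. Under composition both parameters add. Under addition the second parameters add, and we take the larger of the first. We write $\sigma(y)=y_1\cdots y_N$ for the parity function, and $\partial_hG(s)=G(s+h)\overline{G(s)}$ for the multiplicative derivative.

\section{Auxiliary results}\label{aux}

We use freely the Riemann--Roch theorem, the prime number theorem and Chebotarev's theorem for function fields \cite{Ro}. In particular $L$ has divisors of every degree, and $\asymp Q^j$ effective divisors of each large degree $j$. We also use Weil's bound $|\sum_{a\in k_v}\big(\frac{R(a)}v\big)|\le\deg R\cdot|v|^{1/2}$ for a squarefree nonconstant $R\in k_v[Y]$.

The next statement replaces Pellet's formula on a curve. It is the product formula for Weil indices \cite[Proposition 5]{We}, with the local Gauss sums evaluated by the Hasse--Davenport relation.

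\begin{theorem}[Weil]\label{weil}
Put $z=-Q^{-1/2}\sum_{a\in\F_Q}\exp(2\pi i\Tr_{\F_Q/\F_p}(a^2)/p)$, so that $|z|=1$. Let $\omega\ne0$ be a differential, with leading coefficient $a_v\in k_v^\times$ at $v$ in terms of a uniformizer. Put $\epsilon_v(\omega)=1$ if $\ord_v\omega$ is even, and $\epsilon_v(\omega)=-z^{\deg v}\left(\frac{a_v}v\right)$ if it is odd. Then $\prod_v\epsilon_v(\omega)=1$.
\end{theorem}

The following standard inequality results from $t$ applications of Cauchy--Schwarz.

\begin{lemma}\label{box}
Let $H_1,\dots,H_t$ be subgroups of a finite abelian group. Let $G,G_1,\dots,G_t$ be functions bounded by $1$, with $G_i$ invariant under $H_i$. Then
\[\big|\E_s\,G(s)G_1(s)\cdots G_t(s)\big|^{2^t}\le\E_{h_i\in H_i}\E_s\,\partial_{h_1}\cdots\partial_{h_t}G(s).\]
\end{lemma}

We next prove that exact differentials are well distributed to almost all moduli, up to nearly the largest possible degree. We use the Cartier operator $\cC$, given in terms of a uniformizer by
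\[\cC\Big(\sum a_i\pi^i\,\dd\pi\Big)=\sum a_{pi+p-1}^{1/p}\pi^i\,\dd\pi.\]
The maps $s\mapsto s^p$, $\dd$ and $\cC$ form an exact sequence of sheaves of abelian groups
\[0\to\mathcal O(D)\to\mathcal O(pD)\to\Omega^1(pD)\to\Omega^1(D)\to0.\]
Hence the kernel of $\cC$ on $\Omega(pD)$ is $\dd\cL(pD)$ when $\deg D>2g-2$.

\begin{lemma}\label{level}
Let $D$ have large degree $l$. For a reduced divisor $\fa$, let $i(\fa)$ be the index of $\dd\cL(pD)+\Omega(pD-\fa)$ in $\Omega(pD)$. Then $i(\fa)=1$ if $\deg\fa\le1.4\,l$. If $k=(p-1)l-\delta$ with $0\le\delta\le l/(10p)$, then
\[\sum_{\fa\text{ reduced},\ \deg\fa=k}(i(\fa)-1)\ll Q^{k-\delta}.\]
\end{lemma}

\begin{proof}
By the description of the kernel of $\cC$, the number $i(\fa)$ is at most the number of characters of $\Omega(D)$ that are trivial on $\cC\,\Omega(pD-\fa)$.

Write an effective divisor as $\fb=p\fw+\fb_0$, with $0\le\fb_0(v)<p$ for all $v$. We claim that
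\begin{equation}\label{cart}
\cC\,\Omega(pD-\fb)=\Omega(D-\fw)\qquad\text{if }\deg\fb\le1.4\,l.
\end{equation}
The local formula shows that the corresponding map of sheaves is onto, for any $\fb$. Its kernel is the image under $\dd$ of $\mathcal O(pD-\fb-\fb_1)$, where $\fb_1$ is the sum of the distinct places of $\fb_0$. That line bundle has degree at least $0.2\,l$, so its $H^1$ vanishes, and therefore so does $H^1$ of its image. This proves \eqref{cart}, and the first assertion follows.

For the second assertion, fix a divisor $A$ of degree $k$. There are $O(1)$ divisor classes of degree $k$, so it suffices to sum over $\fa=\dv a+A$ with $0\ne a\in\cL(A)$. Put $X=\Omega(pD-A)$. Then $\Omega(pD-\fa)=aX$ and $|X|=Q^\delta|\Omega(D)|$.

Call a character $\chi$ of $\Omega(D)$ \emph{small} if it is trivial on $\Omega(D-\fw)$ for some effective $\fw$ of degree at most $\delta$, and \emph{large} otherwise. For such $\fw$ we have $\deg(pD-\fa-p\fw)>0$, so the elements of $\Omega(pD-\fa)$ have arbitrary jets modulo $p\fw$. If $\fa$ is reduced, the local formula now shows that $\cC(aX)$ maps onto $\Omega(D)/\Omega(D-\fw)$. Thus $i(\fa)-1$ is at most the number of large characters that are trivial on $\cC(aX)$.

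For every $\chi$,
\[\Pr_{a\in\cL(A)}\big[\chi=1\text{ on }\cC(aX)\big]=\E_{a,\omega}\,\chi(\cC(a\omega))=\Pr_{\omega\in X}\big[\chi=1\text{ on }\cC(\cL(A)\omega)\big].\]
We sum the right side over large $\chi$. The term $\omega=0$ contributes at most $Q^{-\delta}$. If $\omega\neq0$, then $\cL(A)\omega=\Omega(pD-\fb)$, where $\fb=\dv\omega+pD-A$ has degree $l+\delta+2g-2$. By \eqref{cart}, at most $Q^{\deg\fw}$ characters are counted, and all of them are small unless $\deg\fw>\delta$. For given $\fw$, the nonzero $\omega$ with $\fb\ge p\fw$ form a proportion $O(Q^{-p\deg\fw})$ of $X$. The total is therefore
\[\ll Q^{-\delta}+\sum_{j>\delta}Q^{(2-p)j}\ll Q^{-\delta}.\]
Since $|\cL(A)|\ll Q^k$, the lemma follows.
\end{proof}

The rest of this section concerns the cube, in the setting of Definition \ref{band}. The first lemma iterates the difference construction for idempotents, familiar from excision in $K$-theory.

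\begin{lemma}\label{parity}
Let $X\subset\{\pm1\}^N$, and suppose that multiplication by $1_X$ is $(d,\varepsilon)$-banded, with $d\ge1$. Then, as a real number,
\[|\E_y\,\sigma(y)1_X(y)|\le(3^{J+1}d/\sqrt b)^J+2^J\varepsilon.\]
\end{lemma}

\begin{proof}
Let $\sigma$ act on $\cF^r$ by multiplication. For an idempotent $E$ commuting with $\sigma$, let $s(E)$ be its rank on the $+1$ eigenspace of $\sigma$ minus its rank on the $-1$ eigenspace. Then $s(1)=0$. If $E_0$ is multiplication by $1_X$, then $s(E_0)=\sum_{y\in X}\sigma(y)$.

Let $\tau_j$ multiply $y_S$ by the sign of $w_j(S)$. Since $\sigma$ sends $S$ to its complement, it anticommutes with $\tau_j$. Given an idempotent $E_{j-1}$ on $\cF^{2^{j-1}}$ commuting with $\sigma$, put $E'=\tau_jE_{j-1}\tau_j$, so that $s(E')=-s(E_{j-1})$. The matrix
\[R=\begin{pmatrix}E'&1-E'\\1-E'&E'\end{pmatrix}\]
is an involution, and it conjugates $\operatorname{diag}(E',1-E')$ to $\Pi_j=\operatorname{diag}(1,0)$. Define $E_j=R\operatorname{diag}(E_{j-1},1-E')R$. This is an idempotent commuting with $\sigma$, with $s(E_j)=2s(E_{j-1})$, and
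\begin{equation}\label{diff}
E_j=\Pi_j+\begin{pmatrix}E'\\1-E'\end{pmatrix}(E_{j-1}-E')\begin{pmatrix}E'&1-E'\end{pmatrix}.
\end{equation}

Let $\widetilde E_0$ be $d$-banded with $\rank(E_0-\widetilde E_0)\le\varepsilon2^N$, and define $\widetilde E_j$ from it by the recursion \eqref{diff}. By induction, $\widetilde E_j$ is $3^jd$-banded and $\rank(E_j-\widetilde E_j)\le4^j\varepsilon2^N$.

Put $\Pi_0=0$. We claim that every nonzero entry of $\widetilde E_j-\Pi_j$ has both weights in the region $|w_1|,\dots,|w_j|\le3^jd$. Consider $\widetilde E_{j-1}-\tau_j\widetilde E_{j-1}\tau_j$. Its nonzero entries join weights whose $j$th coordinates have opposite signs, so both have $|w_j|\le3^{j-1}d$. They satisfy the same bound in the earlier coordinates, by induction and because $\tau_j$ commutes with $\Pi_{j-1}$. The outer factors in \eqref{diff} move weights by at most $3^{j-1}d$, which proves the claim.

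Each value of $w_j(S)$ occurs for a proportion at most $b^{-1/2}$ of the sets $S$, and the coordinates are independent. Since $s(\Pi_J)=0$, we obtain
\[2^J|s(E_0)|=|s(E_J)|\le\rank(E_J-\Pi_J)\le2^{J+N}(3^{J+1}d/\sqrt b)^J+4^J\varepsilon2^N.\qedhere\]
\end{proof}

For $B\in\F_q[x]/M$, let $B^\dagger$ be the element that is inverse to $B$ in each local factor where $B$ is a unit, and is zero in the other local factors.

\begin{lemma}\label{inverse}
Let $A,B,M$ be families of type $(d,m)$ on $\F_p^N$, with $M$ monic of constant positive degree, and let $T\ge m+1$ be an integer. Let $R(y)\in\F_p$ be the trace of the coefficient of $x^{-1}$ in $AB^\dagger/M$. Then multiplication by $R$ on $\cF$ is
\[\big(O(d\log T),\ O((b+1)^Jm^2/T)\big)\text{-banded}.\]
\end{lemma}

\begin{proof}
We may assume that $m$ is an integer. The $p$th power map is $\F_p$-linear, so the coordinates of $B^a$ and $M^a$ have degree $O(d\log(a+1))$. If $X\in\F_q[x]$ and $p^j>\deg X$, then $X/M$ has the same polynomial part as $XM^{p^j-1}x^{-p^j\deg M}$. Hence reducing a family modulo $M$ raises the degree of its coordinates by only $O(dj)$. (Compare \cite{HV} for such uses of Frobenius.)

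Identify $\mathcal V=\prod_{y\in\{\pm1\}^N}\F_q[x]/M(y)$ with $\cF^r$, $r=O(m)$, by taking coordinates of remainders. By the previous paragraph, multiplication by $A$, and by $B^a$ for $a\le2T$, is $d_1$-banded on $\mathcal V$ for some $d_1=O(d\log T)$.

Fix a weight $w$, and let $\mathcal V_w$ be the span of the basis vectors of that weight. The spaces
\[U_j=\sum_{a=m}^{m+j}B^a\mathcal V_w\qquad(0\le j\le T)\]
increase with $j$, and $U_{j+1}=U_j+BU_j$. So one of them, say $U$, satisfies
\[\dim\big((U+BU)/U\big)\le\dim\mathcal V/T.\]
It lies in $B^m\mathcal V$, on which $B$ is invertible with inverse $B^\dagger$. Hence $\dim(U+B^\dagger U)=\dim(U+BU)$, and by induction
\[\dim\big((U+(B^\dagger)^{m+1}U)/U\big)\le(m+1)\dim\mathcal V/T.\]
Now $B^\dagger=(B^\dagger)^{m+1}B^m$, so $B^\dagger\mathcal V_w\subset(B^\dagger)^{m+1}U$. The space $U$ involves only weights within $d_1$ of $w$. Therefore the part of $B^\dagger$ that maps $\mathcal V_w$ to more distant weights has rank $O(m^22^N/T)$.

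Removing this part for each of the $(b+1)^J$ weights leaves a $d_1$-banded operator. Multiplication by $R$ is the composition of a coordinate inclusion $\cF\to\mathcal V$, of $B^\dagger$, of $A$, and of a constant linear map $\mathcal V\to\cF$. The lemma follows.
\end{proof}

\begin{corollary}\label{cube}
Let $N$ be large, and let $\Phi_1,\dots,\Phi_s$ be rational phases of type $(d,m)$ on $\F_p^N$, with $d,m\ge1$ and $d\log(2m)\le N^{1/3}$. Then
\[\E_{y\in\{\pm1\}^N}\,\sigma(y)\Phi_1(y)\cdots\Phi_s(y)\ll_s\exp(-c\log^2N).\]
\end{corollary}

\begin{proof}
Let $J=\lfloor(\log N)/12\rfloor$, let $b$ be the largest odd integer with $Jb\le N$, and fix all but $Jb$ of the coordinates. Averaging over polynomials $\lambda$ of degree less than $\deg M$, we have
\[1_{\gcd(B,M)=1}\,e(A\overline B/M)=\E_\lambda\,e(-\lambda/M)\,e\big((A+\lambda B)B^\dagger/M\big),\]
and $e(-\lambda/M)$ does not depend on $y$. So it suffices to bound the correlation of $\sigma$ with the level sets of a sum $R$ of $s$ functions as in Lemma \ref{inverse}, of type $(d,2m)$.

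Take $T=\lceil m^2\exp(\log^3N)\rceil$. Then $1_{R=a}=1-(R-a)^{p-1}$ is $(N^{1/3+o(1)},\varepsilon)$-banded with $\varepsilon\ll_s\exp(-\frac12\log^3N)$. Since $3^J\le N^{1/10}$, Lemma \ref{parity} gives the bound $(N^{-1/15+o(1)})^J+2^J\varepsilon$.
\end{proof}

\section{M\"obius is orthogonal to rational phases}\label{mob}

\begin{theorem}\label{curve}
Let $D$ be a divisor of $L$ of degree $n$, and let $\Phi$ be a rational phase of type $(n^{1/160},\exp(n^{1/160}))$ on $\cL(D)$. Then
\[\E_{\xi\in\cL(D)}\,\mu_D(\xi)\Phi(\xi)\ll\exp(-c\log^2n).\]
\end{theorem}

Theorem \ref{main} follows by taking $L=K$ and $D=n\infty$. Indeed, extend the families from $\mathcal M_n$ to $\cL(D)$ by ignoring the coefficient of $x^n$, and multiply $B$ by the indicator that this coefficient is $1$. This raises $d$ by $O(1)$.

We fix the parameters for this section. Choose $\gamma\equiv n\bmod p$ with $n^{1/10}\le\gamma<n^{1/10}+p$, and put
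\[\ell=(n-\gamma)/p,\qquad\Delta=\lfloor n^{1/8}\rfloor,\qquad N=\lfloor n^{1/25}\rfloor.\]
Thus $N^2=o(\gamma)$ and $\gamma=o(\Delta)$. Let $S_0$ be a fixed finite set of places generating the divisor class group. The theorem depends only on the class of $D$, so we may assume that
\[D=pD_0+D_1,\qquad\deg D_0=\ell,\qquad\deg D_1=\gamma,\]
with $D_0$ and $D_1$ supported on $S_0$. Let $\fe$ be a sum of $N$ distinct places of degree $N$. Let $\Gamma$ be the set of $u\in\cL(D_1)$ that vanish at no place of $\fe$. It contains at least half of $\cL(D_1)$.

Put $V=\cL(D)$, and for $u\in\cL(D_1)$ put $V_u=\{us^p:s\in\cL(D_0)\}\subset V$. For $u\in\Gamma$, a coset $\xi+V_u$ is a \emph{line in direction $u$}. The differential $\dd(\xi/u)$ is constant on each line. When it is nonzero, define
\[Z=\dv\dd(\xi/u)+pD_0+2\fu,\qquad\text{where }\fu=\dv u+D_1.\]
Since $\xi/u\in\cL(pD_0+\fu)$, the divisor $Z$ is effective. Its degree is $n+\gamma+2g-2$. Let $\kappa_u(\xi)$ be $1$ if $\dd(\xi/u)$ has a simple zero at every place of $\fe$, and $0$ otherwise.

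\begin{definition}
A line in direction $u$ is \emph{good} if $\kappa_u=1$ on it and every place of $Z$ has degree at most $\ell-\Delta$.
\end{definition}

Theorem \ref{curve} follows at once from Lemmas \ref{good} and \ref{sample} below, with $G=\mu_D\Phi$.

\begin{lemma}\label{good}
The average of $\mu_D\Phi$ on a good line is $O(\exp(-c\log^2n))$.
\end{lemma}

\begin{proof}
Let the line be $\xi+V_u$. For $s\in\cL(D_0)$ put $\varphi_s=\xi/u+s^p$ and
\[\fa_s=\dv(\xi+us^p)+D=\dv\varphi_s+pD_0+\fu.\]
For each place $v$ define
\[G_v(s)=\mu(\fa_s(v)\,v)\,z^{\fa_s(v)\deg v}\big/\epsilon_v(\dd\varphi_0/\varphi_s).\]
Let $\Sigma$ be the union of $S_0$ and the supports of $Z$ and $\fu$. If $v\notin\Sigma$, then $\dd\varphi_s=\dd\varphi_0$ has order $0$ at $v$. So either $\varphi_s$ is a unit at $v$, or it has a simple zero and $\dd\varphi_0/\varphi_s$ has a simple pole with residue $1$. In both cases $G_v(s)=1$. Theorem \ref{weil} now gives
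\[\mu(\fa_s)=z^{-n}\prod_{v\in\Sigma}G_v(s).\]

The factor $G_v(s)$ vanishes if $\fa_s(v)\ge2$. Otherwise it depends only on the order and the leading coefficient of $\varphi_s$ at $v$. Hence $G_v$ is invariant under $\cL(D_0-v)$. If $v$ is a place of $\fe$, write $\varphi_0(v)=\alpha_v^p$. Since $\dd\varphi_0$ has a simple zero at $v$ and $p$ is odd, $G_v(s)$ is a unimodular constant times $\big(\frac{s(v)+\alpha_v}v\big)$ whenever $s(v)\ne-\alpha_v$.

The places of $\Sigma$ outside $\fe$ have total degree at most $2n$, and each has degree at most $\ell-\Delta$. Group them into divisors $T_1,\dots,T_t$ of degree at most $\ell-\Delta$, where $1\le t=O(1)$. Apply Lemma \ref{box} with $H_i=\cL(D_0-T_i)$. It remains to bound
\begin{equation}\label{left}
\E_{h_i\in H_i}\E_s\,\partial_{h_1}\cdots\partial_{h_t}\Big(\Phi(\xi+us^p)\prod_{v\le\fe}G_v(s)\Big).
\end{equation}

Since $\Delta\ge N^2+2g$, each $H_i$ maps onto $\prod_{v\le\fe}k_v$. So, for all but a proportion $O(NQ^{-N})$ of the tuples $(h_i)$, the $2^t$ subset sums of $h_1(v),\dots,h_t(v)$ are distinct for every $v\le\fe$. Fix such a tuple. Then $f_v=\partial_{h_1}\cdots\partial_{h_t}G_v$ is a function of $s(v)\in k_v$. Away from $2^t$ points, it is the quadratic character of a squarefree polynomial of degree $2^t$. By Weil's bound, all but $O(|v|^{1/2})$ elements of $k_v$ can be arranged in disjoint pairs on which $f_v$ takes the values $1$ and $-1$.

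Choose a linear splitting $\cL(D_0)=\cL(D_0-\fe)\oplus\bigoplus_{v\le\fe}k_v$. The pairs partition all but a proportion $O(NQ^{-N/2})$ of $\cL(D_0)$ into cubes
\[\Big\{s_0+\sum_{v\le\fe}y_vs_v:\ y\in\{\pm1\}^N\Big\}\]
on which $\prod_vf_v=\sigma(y)$. The map $s\mapsto\xi+us^p$ is affine over $\F_p$. Hence the other factor in \eqref{left} is a product of $2^t$ rational phases in $y$, of the same type as $\Phi$. Since $n^{1/80}=o(N^{1/3})$, Corollary \ref{cube} applies on every cube.
\end{proof}

To pass from good lines to $V$, we first describe the characters that are constant on lines in many directions.

\begin{lemma}\label{major}
There is a set $\Xi$ of $Q^{O(\gamma)}$ characters of $V$ with the following properties.
\begin{enumerate}
\item Each $\chi\in\Xi$ is trivial on $\cL(D-p\fg)$ for some effective $\fg$ of degree $O(\gamma)$.
\item If $\chi\notin\Xi$, then $\chi$ is trivial on $V_u$ for a proportion $O(Q^{-\gamma/p})$ of the $u\in\Gamma$.
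\end{enumerate}
\end{lemma}

\begin{proof}
The set $U_\chi$ of $u\in\cL(D_1)$ with $\chi$ trivial on $V_u$ is a subgroup. Let $\Xi$ consist of the $\chi$ for which $U_\chi$ spans $L$ over $L^p$.

Suppose that $\chi\notin\Xi$. As $1,x,\dots,x^{p-1}$ is a basis of $L$ over $L^p$, some $x^i$ lies outside the span of $U_\chi$. Put $D_2=\lfloor(D_1+\dv x^i)/p\rfloor$, which has degree $\gamma/p-O(1)$. The subgroup $\{x^is^p:s\in\cL(D_2)\}$ of $\cL(D_1)$ meets $U_\chi$ only in $0$. This proves (2).

Suppose that $\chi\in\Xi$, and choose a basis $u_1,\dots,u_p\in U_\chi$. The formula $(s_i)\mapsto\sum u_is_i^p$ defines an injective map of vector bundles of rank $p$, from $\mathcal O(D_0)^{\oplus p}$ to the Frobenius pushforward of $\mathcal O(D)$. By Riemann--Roch its cokernel has dimension
\[(n+1-g)-p(\ell+1-g)=O(\gamma).\]
It is therefore annihilated by an effective divisor $\fg$ of degree $O(\gamma)$, and the image contains the pushforward of $\mathcal O(D-p\fg)$. Taking global sections gives $\cL(D-p\fg)\subset\sum_iV_{u_i}$, which proves (1). There are $Q^{O(\gamma)}$ bases, and each accounts for $Q^{O(\gamma)}$ characters.
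\end{proof}

\begin{lemma}\label{sample}
Let $G:V\to\mathbb C$ be bounded by $1$, and suppose that its average on every good line has absolute value at most $\eta$. Then $\E_VG\ll\sqrt n\,\eta+Q^{-N/2}$.
\end{lemma}

\begin{proof}
\emph{Step 1: a minorant for the good lines.} Put $k=(p-1)\ell-\Delta$. We use two sets of reduced divisors, all of whose places have degree greater than $\Delta$:
\begin{itemize}
\item $\cA$ consists of those of degree $k$ that have at most $\log^2n$ places, each of degree at most $\ell/2$;
\item $\cB$ consists of those of degree at most $\ell+2\Delta$ that contain a place of degree greater than $\ell-\Delta$.
\end{itemize}
On a line with $\kappa_u=1$, let $W^+$ and $W^-$ count the divisors $\fa\le Z$ in $\cA$ and in $\cB$ respectively. Clearly $W^+\le\exp(O(\log^3n))$.

Suppose that such a line is not good, and let $Z'$ be the sum of the distinct places of $Z$ of degree greater than $\Delta$. Since $\deg Z-k\le\ell+2\Delta$, the map $\fa\mapsto Z'-\fa$ injects the divisors counted by $W^+$ into those counted by $W^-$. Therefore
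\begin{equation}\label{minor}
\kappa_u(W^+-W^-)\le\kappa_uW^+1_{\mathrm{good}}.
\end{equation}

Put $\alpha=\sum_{\fa\in\cA}Q^{-\deg\fa}$ and $\beta=\sum_{\fa\in\cB}Q^{-\deg\fa}$. Then $\alpha\ll1$. A member of $\cB$ is a place of degree in $(\ell-\Delta,\ell+2\Delta]$ plus a divisor of degree at most $3\Delta$, so $\beta\ll\Delta^2/n\le n^{-3/4}$.

For a lower bound on $\alpha$, start with a reduced $\fa_1$ whose places have degrees in $(\Delta,\sqrt n]$. The sum of $Q^{-\deg\fa_1}$ over these is $\prod(1+|v|^{-1})\gg\sqrt n/\Delta$. With this weighting the mean number of places is $O(\log n)$, so at least half of the sum comes from $\fa_1$ with at most $\frac12\log^2n$ places. Complete such an $\fa_1$ to degree $k$ with $4(p-1)$ distinct places of degrees in $[\ell/5,\ell/3]$. There are $\gg\ell^{4(p-1)-1}$ choices for their degrees, so the completions have total weight $\gg1/\ell$. Hence $\alpha\gg n^{-5/8}$, and
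\begin{equation}\label{gap}
\alpha-\beta\ge1/n.
\end{equation}

\emph{Step 2: the weights are independent of small moduli.} Fix $u\in\Gamma$. Let $\Psi:V\to\mathbb C$ be bounded by $1$, supported where $\kappa_u=1$, and invariant under $\cL(D-p\fg)$, where $\fg$ is effective of degree $O(\gamma)$. A divisor $\fa\in\cA\cup\cB$ is disjoint from $S_0$, $\fu$ and $\fg$, because its places have degree greater than $\Delta$. So $\fa\le Z$ means that $\xi$ lies in the kernel of the homomorphism $\xi\mapsto\dd(\xi/u)\bmod\fa$, whose target has order $Q^{\deg\fa}$.

The function $\Psi$ is invariant under $u\cL(p(D_0-\fg))$. The image of this subgroup has index $i(\fa)$, in the notation of Lemma \ref{level} for the divisor $D_0-\fg$. Expanding in characters of the target, we get
\[\big|\E\,\Psi1_{\fa\le Z}-Q^{-\deg\fa}\,\E\Psi\big|\le Q^{-\deg\fa}(i(\fa)-1).\]
Lemma \ref{level} applies with $\delta=\Delta-(p-1)\deg\fg\ge\Delta/2$, and gives
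\begin{equation}\label{indep}
\E\,\Psi W^+=\alpha\,\E\Psi+O(Q^{-\Delta/2}),\qquad\E\,\Psi W^-=\beta\,\E\Psi.
\end{equation}

\emph{Step 3: the line averages are small.} The function $\kappa_u$ is invariant under $\cL(D-p\fe)$. It asks that at each place of $\fe$ the linear Taylor coefficient of $\xi/u$ vanish and the quadratic one not vanish. So its mean is
\[\rho=\big(Q^{-N}(1-Q^{-N})\big)^N\gg Q^{-N^2}.\]

Let $H_u(\xi)$ be the average of $G$ on $\xi+V_u$. It is the part of the Fourier expansion of $G$ supported on the characters trivial on $V_u$. Write $H_u=H_u^\sharp+H_u^\flat$, where $H_u^\sharp$ contains the characters in $\Xi$. By Lemma \ref{major}(2) and Parseval's identity,
\begin{equation}\label{flat}
\E_{u\in\Gamma}\E_V|H_u^\flat|^2\ll Q^{-\gamma/p}.
\end{equation}
By Lemma \ref{major}(1) we may apply \eqref{indep} to each of the $Q^{O(\gamma)}$ terms of $\kappa_u|H_u^\sharp|^2$. Together with \eqref{minor}, this gives
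\[(\alpha-\beta)\,\E\,\kappa_u|H_u^\sharp|^2\le\E\,\kappa_uW^+1_{\mathrm{good}}|H_u^\sharp|^2+O(Q^{-\Delta/3}).\]
On a good line $|H_u^\sharp|^2\le2\eta^2+2|H_u^\flat|^2$. For the first term we use $\E\,\kappa_uW^+\ll\rho$, which follows from \eqref{indep}. For the second we use the pointwise bound on $W^+$. Averaging over $u$, and using \eqref{gap} and \eqref{flat}, we obtain
\[\E_{u\in\Gamma}\E_V\,\kappa_u|H_u|^2\ll n\big(\eta^2\rho+Q^{-\gamma/(2p)}\big).\]

\emph{Step 4: removing $\kappa_u$.} Put $m(\xi)=\rho^{-1}\E_{u\in\Gamma}\kappa_u(\xi)$. Since $\kappa_u$ is constant on lines, $\E\,\kappa_uG=\E\,\kappa_uH_u$. By Cauchy--Schwarz and $N^2=o(\gamma)$,
\[\E\,mG\ll\sqrt n\,\eta+Q^{-N}.\]
Suppose that $\xi$ vanishes at no place of $\fe$. As $u$ runs over $\Gamma$, the class of $\xi/u$ modulo $3\fe$ is uniform among the units, so $m(\xi)=1$. The other $\xi$ have density at most $NQ^{-N}$. Since $m\ge0$ has mean $1$, we get $\E|m-1|\le2NQ^{-N}$, and the lemma follows.
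\end{proof}

\section{Roots of congruences to prime moduli}\label{cong}

A place $v$ of $L$ above $P$ has \emph{relative degree one} if $k_v=\F_q[x]/P$. For such $v$, and $\theta\in L$ regular at $v$, the fraction $\theta(v)/P\in\T$ is defined. We deduce Theorem \ref{roots} from the following bound for Weyl sums. Constants may now depend on $\theta_1,\dots,\theta_s$.

\begin{theorem}\label{weyl}
Let $\theta_1,\dots,\theta_s\in L$, with $1,\theta_1,\dots,\theta_s$ linearly independent over $K$. Let $\theta=\sum h_i\theta_i$, where the $h_i\in\F_q[x]$ have degree $O(n^{1/5})$ and are not all zero. Then
\[\sum_v e(\theta(v)/P)\ll Q^n\exp(-c\log^2n),\]
where $v$ runs over the places of degree $n$ and relative degree one, and $P$ is the prime below $v$.
\end{theorem}

Fix a finite set $S$ of places of $K$ containing $\infty$, the places ramified in $L$, and the places below the poles of the $\theta_i$. Take $S$ so large that the places above it generate the divisor class group of $L$. For an effective divisor $\fc$ with no place above $S$, let $\Nm\fc\in\F_q[x]$ be its monic norm. Call $\fc$ \emph{admissible} if, in addition, all its places have relative degree one and distinct places lie above distinct primes. The quotient of the ring of $S$-integers by $\fc$ is then $\F_q[x]/\Nm\fc$. Let $\nu_\fc$ be the image of $\theta$, and define
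\[\Phi(\fc)=e(\nu_\fc/\Nm\fc)\ \text{ if $\fc$ is admissible},\qquad\Phi(\fc)=0\ \text{ otherwise}.\]

\begin{lemma}\label{twist}
If $\log^{200}n\le j\le n$ and $\fb$ is effective of degree at most $n$, then
\[\sum_{\deg\fa=j}\mu(\fa)\Phi(\fa+\fb)\ll Q^j\exp(-c\log^2j).\]
\end{lemma}

\begin{proof}
We may assume that $\fb$ has no place above $S$, and restrict $\fa$ to one divisor class. Write $\fa=\dv\xi+D$ and $\fb=\dv\beta+D'$, where $D$ and $D'$ are fixed, supported above $S$, and have coefficients $O(n)$. By Theorem \ref{curve}, it suffices to show that $\Phi(\fa+\fb)$ is a rational phase of type $(O(1),O(n))$ in $\xi\in\cL(D)$.

Put $\fc=\fa+\fb$ and $\zeta=\beta\xi$. Let $\zeta^*$ be the product of the other conjugates of $\zeta$, so that $\zeta\zeta^*=\Nm_{L/K}\zeta$. Both $\zeta^*$ and the norm are polynomial maps of bounded degree in $\xi$. Let $\iota(\xi)$ be the indicator that $\xi\neq0$ and $\fa$ has no place above $S$. It depends on $O(1)$ linear forms, so it also has bounded degree.

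There is a fixed $S$-unit $u_1\in K$ such that $u_1\Nm_{L/K}\zeta$ is always a polynomial of degree at most $m=f(j+\deg\fb)$, and is a nonzero constant multiple of $\Nm\fc$ when $\iota(\xi)=1$. Let $\lambda$ be its coefficient of $x^m$. Choose an $S$-unit $u_2\in\F_q[x]$ of degree $O(n)$ that clears the denominators in
\[A=u_2\Tr_{L/K}(\theta\zeta^*),\qquad B=\iota(\xi)\,u_2\Tr_{L/K}(\zeta^*),\]
and put $M=x^m+\lambda^{q-2}(u_1\Nm_{L/K}\zeta-\lambda x^m)$. These are families of type $(O(1),O(n))$. If $\iota(\xi)=0$, their rational phase vanishes.

Suppose that $\iota(\xi)=1$, so that $M=\Nm\fc$, and let $P\mid M$. Multiplication by $\zeta$ on the $S$-integers modulo $P$ has $0$ as an eigenvalue. The trace of $\zeta^*$ is the sum of the products of all the eigenvalues but one. So it is nonzero modulo $P$ exactly when the eigenvalue $0$ is simple. This happens exactly when $\fc$ has only one place above $P$, and that place has relative degree one. Thus $\gcd(B,M)=1$ if and only if $\fc$ is admissible.

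In that case $\theta\equiv\nu_\fc\bmod\zeta$, and hence $\theta\zeta^*\equiv\nu_\fc\zeta^*\bmod M$. Taking traces gives $\nu_\fc\equiv A\overline B\bmod M$.
\end{proof}

From now on $k=\lfloor\sqrt n\rfloor$. The next lemma is Hooley's argument \cite{Ho}, applied to several divisors at once.

\begin{lemma}\label{hooley}
There is $0<\delta\le1$ with the following property. Let $1\le r\le\log n$, and let $\fd$ be an effective divisor whose places have degree at most $k^{1/3}$. Let $\fa_1,\dots,\fa_r$ and $\fb$ be independent uniformly random effective divisors of prescribed degrees, with $\deg\fa_i\in[k/2,k]$ and $\deg\fb\in[n/2,n]$. Then
\[|\E\,\Phi(\fd+\fa_1+\dots+\fa_r+\fb)|\le n^{O(1)}\big((Ck^{-\delta})^r+q^{-\sqrt k}\big).\]
\end{lemma}

\begin{proof}
Let $\mathcal P$ be the set of primes of degree greater than $\sqrt k$ that split completely in the Galois closure of $L/K$. None lies below $\fd$. A nonzero difference of conjugates of $\theta$ has height $O(n^{1/5})=o(\sqrt k)$, so it has no zero above $\mathcal P$. Hence, for $P\in\mathcal P$ and independent uniform places $v,v'$ above $P$,
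\begin{equation}\label{coll}
\Pr[\theta(v)=\theta(v')]=[K(\theta):K]^{-1}\le1/2.
\end{equation}

Put $\fa=\sum\fa_i$. The probability that $\fa$ contains two places, counted with multiplicity, above the same $P\in\mathcal P$ is $O(r^2q^{-\sqrt k})$. Discard these tuples. Let $\mathcal Q$ be the set of $P\in\mathcal P$ below $\fa$. Call two tuples equivalent if they differ only in the choice of the place $v_P$ above each $P\in\mathcal Q$. Within a class, the $v_P$ are independent and uniform.

Fix a class and a divisor $\fb$. We may assume that $\fd+\fa+\fb$ has no place above $S$. Put $b=\Nm\fb$ and $a_P=\Nm(\fd+\fa)/P$. If $P\in\mathcal Q$ does not divide $b$, then admissibility does not depend on $v_P$. By the Chinese remainder theorem, $\Phi$ depends on $v_P$ only through the factor $e(\theta(v_P)\overline{a_Pb}/P)$. So the average of $\Phi$ over the class is at most
\[\prod_{P\in\mathcal Q}|\rho_P(b)|,\qquad\rho_P(b)=\E_{v\mid P}\,e\big(\theta(v)\overline{a_Pb}/P\big),\]
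in absolute value, where we set $\overline0=0$.

By \eqref{coll}, the mean of $|\rho_P|^2$ over all residues modulo $P$ is at most $1/2$. Since $\deg\prod_{\mathcal Q}P\le\deg b$, the product has mean square at most $2^{-|\mathcal Q|}$ over the monic $b$ of the given degree. The number of $\fb$ with norm $b$ is at most the $[L:K]$-fold divisor function of $b$, whose mean square is $n^{O(1)}$. By Cauchy--Schwarz, the average over the class and over $\fb$ is at most $n^{O(1)}2^{-|\mathcal Q|/2}$.

We have $2^{-|\mathcal Q|/2}=\prod_iG(\fa_i)$, where $G$ is the completely multiplicative function equal to $2^{-1/2}$ at places above $\mathcal P$ and to $1$ at the others. Let $\Lambda$ be the von Mangoldt function on divisors. From $\deg=\Lambda*1$ and $\sum_{\deg\fc=i}\Lambda(\fc)\ll Q^i$ we get, for $k/2\le j\le k$,
\[\E_{\deg\fc=j}\,G(\fc)\ll\frac1k\prod_{\deg v\le k}\Big(1-\frac{G(v)}{|v|}\Big)^{-1}\ll\exp\Big(-\frac14\sum_{\substack{v\text{ above }\mathcal P\\\deg v\le k}}\frac1{|v|}\Big).\]
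By Chebotarev's theorem the last sum is $\gg\log k$. The lemma follows from the independence of the $\fa_i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{weyl}]
We work in the ring of functions on effective divisors, under convolution. Let $\bU_j$ and $\bM_j$ be the restrictions of $1$ and $\mu$ to degree $j$, and put $\bU=\sum\bU_j$ and $\bM=\sum\bM_j$. Thus $\bM\bU$ is the identity of the ring, which we denote by $1$. Define
\[\langle G\rangle=Q^{-n}\sum_{\deg\fc=n}G(\fc)\Phi(\fc),\qquad\|G\|=\sum_{\deg\fc\le n}|G(\fc)|\,Q^{-\deg\fc}.\]
The seminorm is submultiplicative, and $\|\bU_j\|,\|\bM_j\|\ll1$.

Put $y=\lfloor k^{\delta/4}\rfloor$. By Lemma \ref{twist} there is $0<c_1\le1$ such that, with $\varepsilon=\exp(-c_1\log^2n)$,
\begin{equation}\label{ideal}
\langle\bM_iG\rangle\ll\varepsilon\|G\|\qquad\text{for all $i>y$ and all $G$}.
\end{equation}
Since $\Lambda=\bM\sum_jj\bU_j$, it follows that
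\begin{equation}\label{lambda}
\langle\Lambda\rangle=\sum_{a\le y}(n-a)\langle\bM_a\bU\rangle+O(n^3\varepsilon).
\end{equation}

Let $\bU_{\le k}=\sum_{j\le k}\bU_j$. The product $\bM\bU_{\le k}$ agrees with $\bM\bU$ in degrees at most $k$, so it equals $1+\bH+\bH'$, where
\[\bH=\sum_{\substack{j\le k<i+j\\i\le y}}\bM_i\bU_j,\qquad\bH'=\sum_{\substack{j\le k<i+j\\i>y}}\bM_i\bU_j.\]
Multiplying by $\bU$ gives
\[\bU=\bU_{\le k}-\bH\bU-\bH'\bU.\]
Let $r=\lfloor\frac12c_1\log n\rfloor$, and multiply this identity by $\bM_a\bH^t$, where $a\le y$ and $0\le t<r$. The first term on the right is supported in degrees less than $n$. The last is bounded by \eqref{ideal}, using $\|\bH\|\le Cy^2\le n$. Hence
\[\langle\bM_a\bH^t\bU\rangle=-\langle\bM_a\bH^{t+1}\bU\rangle+O(n^{t+3}\varepsilon),\]
and therefore
\[|\langle\bM_a\bU\rangle|\le|\langle\bM_a\bH^r\bU\rangle|+O(n^3\varepsilon^{1/2}).\]

Expand $\bH^r$ into at most $y^{2r}$ products, and fix the divisors that carry M\"obius factors. Their sum $\fd$ has places of degree at most $y$. What remains is a sum over $r$ free divisors with degrees in $(k-y,k]$, and one free divisor of degree at least $n/2$. By Lemma \ref{hooley},
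\[|\langle\bM_a\bH^r\bU\rangle|\le n^{O(1)}(Cy^2)^r\big((Ck^{-\delta})^r+q^{-\sqrt k}\big)\ll\exp(-c\log^2n),\]
because $y^2\le k^{\delta/2}$. By \eqref{lambda}, $\langle\Lambda\rangle$ satisfies a bound of the same form. Proper multiples of places contribute $O(Q^{-n/3})$ to $\langle\Lambda\rangle$, and $\Phi$ vanishes at places of relative degree greater than one. The theorem follows.
\end{proof}

We translate this into a count of points in boxes. Suppose that a box $I\subset\T^s$ prescribes at most $n^{1/5}$ coefficients in each coordinate. Then $1_I-\operatorname{vol}(I)$ is a combination of nontrivial characters $\alpha\mapsto e(\sum h_i\alpha_i)$ with $\deg h_i<n^{1/5}$, and the absolute values of the coefficients sum to at most $1$. Any other box is contained in a box of this kind that has volume at most $q^{-\lfloor n^{1/5}\rfloor}$. Hence, uniformly in all boxes,
\begin{equation}\label{boxes}
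\sum_v\Big(1_I\Big(\frac{\theta_1(v)}P,\dots,\frac{\theta_s(v)}P\Big)-\operatorname{vol}(I)\Big)\ll Q^n\exp(-c\log^2n),
\end{equation}
with $v$ as in Theorem \ref{weyl}. Here $\deg P=fn$, so $Q^n=q^{\deg P}$.

\begin{proof}[Proof of Theorem \ref{roots}]
Let $\vartheta$ be a root of $F$, and take $L=K(\vartheta)$ and $\theta_i=\vartheta^i$ for $1\le i<\deg F$. For all but finitely many $P$, the map $v\mapsto\vartheta(v)$ is a bijection from the places of relative degree one above $P$ to the roots of $F$ modulo $P$. So the first assertion is \eqref{boxes}.

For the second, let $\widetilde L$ be the splitting field and $H=\operatorname{Gal}(\widetilde L/L)$. The factorization type of $F$ modulo $P$ is the cycle type of the Frobenius class of $v$ in $H$, and a cycle type depends only on the cyclic group generated. By Artin's induction theorem over $\mathbb Q$ \cite[\S13.1]{Se}, the indicator of a cycle type is a rational combination of permutation characters $\operatorname{Ind}_{H'}^H1$. The value of such a character at the Frobenius class of $v$ is the number of places of $\widetilde L^{H'}$ above $v$ that have relative degree one. It therefore suffices to apply \eqref{boxes} to each field $\widetilde L^{H'}$, with the same elements $\theta_i$.
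\end{proof}

\begin{proof}[Proof of Corollary \ref{joint}]
Let $\vartheta_1,\dots,\vartheta_{\deg F}$ be the roots of $F$. Suppose that $\sum a_i\vartheta_i\in K$, where $a_i\in K$ and $a_i\neq a_j$ for some $i,j$. Applying the transposition $(i\,j)$ and subtracting gives $\vartheta_i=\vartheta_j$, which is false. So $1$ and the roots other than the last are linearly independent over $K$. For all but finitely many $P$, the places of the splitting field of relative degree one above $P$ correspond to the orderings of a complete set of roots modulo $P$. The corollary is now \eqref{boxes} for the splitting field.
\end{proof}

\end{document}
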